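# Global well-posedness of the planar Keller–Segel equation beyond blow-up, and its mean-field limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the parabolic-elliptic Keller–Segel equation in $\mathbb R^2$, in the measure formulation of Poupaud and Dolbeault–Schmeiser, has exactly one global solution for every finite nonnegative initial measure. The solution depends continuously on the data through all blow-ups and all collisions of point masses. We deduce the mean-field limit for every mass and all times when the kernel is regularized at an arbitrarily small scale. For the unregularized particle system we prove convergence up to explosion, and we show that the explosion time converges to the blow-up time of the equation.

## 1. Introduction

We study
$$\partial_t f=\Delta f-\operatorname{div}\big(f\,(K*f)\big),\qquad K(x)=-\frac{x}{2\pi|x|^2},\quad K(0)=0. \tag{1}$$
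Solutions of mass larger than $8\pi$ form Dirac masses in finite time. We ask whether the evolution is determined after that time, and whether it describes the underlying particles.

Let $\mathcal M$ be the set of finite nonnegative measures on $\mathbb R^2$ with the narrow topology, and write $\mu(\varphi)=\int\varphi\,d\mu$. An atom is *heavy* if its mass is at least $8\pi$, and *light* otherwise. Put
$$H_\varphi(x,y)=K(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y)).$$
This function vanishes on the diagonal and is bounded by $\|\nabla^2\varphi\|_\infty/2\pi$.

**Definition** ([P], [DS]). A narrowly continuous curve $t\mapsto f_t\in\mathcal M$ is a *solution* if there is a measurable family $\nu_t$ of measures with values in the nonnegative symmetric matrices such that
$$\operatorname{tr}\nu_t\le\sum_z f_t(\{z\})^2\delta_z \tag{2}$$
and, for all $\varphi\in C_c^\infty(\mathbb R^2)$,
$$f_t(\varphi)=f_0(\varphi)+\int_0^t\Big[f_s(\Delta\varphi)+\frac12\iint H_\varphi\,df_s\,df_s-\frac1{4\pi}\int\nabla^2\varphi:d\nu_s\Big]ds. \tag{3}$$

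The weak solutions of Fournier and Tardy [FT1] are those with defect $\nu=0$. Throughout, $M=f_0(\mathbb R^2)>0$, and $\rho_t$ denotes $f_t$ with its heavy atoms removed.

### Previous results

*Before blow-up.* Bedrossian and Masmoudi [BM] proved local existence and uniqueness of *mild* solutions when $f_0$ has no heavy atom. By Wei [W], these are global if $M\le8\pi$. Fournier and Tardy [FT1] gave a short construction of weak solutions for $M<8\pi$, with a view to the mean-field limit. Uniqueness of weak solutions was left open even for subcritical mass; see [T1].

*After blow-up.* Dolbeault and Schmeiser [DS], following Poupaud [P], constructed global solutions of (2)–(3) as subsequential limits. They derived equations for the atoms under a smoothness assumption. Velázquez [V] proved local well-posedness of a related point-dynamics model for regular data. Limits of approximate or smooth solutions are analysed in [LSV] and [CLW]. Well-posedness after blow-up and a rigorous description of the solution are listed as open in [T2, §1.1] (November 2026).

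*Particles.* For the singular system in the plane, convergence along subsequences was proved for $M<2\pi$ in [FJ] and for $M\le8\pi$ in [T1]. Quantitative convergence is known on the torus for subcritical mass and regular data [BJW], [CRS]. Haškovec and Schmeiser [HS] studied the limit beyond blow-up, leaving uniqueness and propagation of chaos open.

### New results

**Theorem 1 (well-posedness).** Let $f_0\in\mathcal M$.

(a) There is a solution $f$ on $[0,\infty)$ starting from $f_0$. Every solution starting from $f_0$, on any time interval, coincides with it.

(b) The map $f_0\mapsto f$ is continuous from $\mathcal M$ to $C([0,\infty),\mathcal M)$, with locally uniform convergence in time.

(c) For each $t_0\ge0$ there is $\delta>0$ such that, on $[t_0,t_0+\delta]$,
$$f_t=\rho_t+\sum_{j=1}^Jm_j(t)\delta_{X_j(t)},\qquad J\geq 0,$$
where the $X_j$ are continuous and distinct and the $m_j\ge8\pi$ are continuous and nondecreasing. For $t>t_0$, $\rho_t$ is an $L^1$ function, smooth in $x$ away from the atoms, $K*\rho_t$ is bounded, the $X_j$ are locally Lipschitz, and
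$$\dot X_j=(K*f_t)(X_j),\qquad \partial_t\rho=\Delta\rho-\operatorname{div}(\rho\,K*f)-\sum_j\dot m_j\,\delta_{X_j}. \tag{4}$$

Let $T^*$ be the first time at which $f_t$ has a heavy atom.

**Theorem 2 (blow-up).**

(a) Suppose $f_0$ has no heavy atom. Then $T^*>0$, and $T^*=\infty$ if and only if $M\le8\pi$. A solution with $\nu=0$ exists on $[0,T]$ if and only if $T\le T^*$, and it is unique.

(b) If $M>8\pi$, the mass of the largest atom of $f_t$ tends to $M$ as $t\to\infty$.

A *regularization* is a sequence of bounded kernels $K_N=\omega_NK$, where $\omega_N$ is even, $0\le\omega_N\le1$, and $\omega_N\to1$ locally uniformly on $\mathbb R^2\setminus\{0\}$. An example is the kernel $-x/(2\pi(|x|^2+\varepsilon_N))$ of [FT1], with $\varepsilon_N\to0$ at any speed. Consider
$$dZ^i_t=\sqrt2\,dB^i_t+\frac MN\sum_{j=1}^NK_N(Z^i_t-Z^j_t)\,dt,\qquad \mu^N_t=\frac MN\sum_{i=1}^N\delta_{Z_t^i}. \tag{5}$$
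Let $d_{\rm BL}$ be the bounded Lipschitz distance.

**Theorem 3 (mean-field limit).** Assume $\mu_0^N\to f_0$ in probability, and let $T<\infty$.

(a) For every regularization, $\sup_{t\le T}d_{\rm BL}(\mu^N_t,f_t)\to0$ in probability. The solutions of (1) with $K$ replaced by $K_N$, and with data converging to $f_0$, also converge to $f$.

(b) Let $Z$ instead be the unregularized process of [FT2], with $K_N=K$, started from distinct points, and let $\zeta_N$ be its explosion time. If $f_0$ has no heavy atom, then, in probability,
$$\zeta_N\to T^*\ \text{ in }[0,\infty],\qquad \sup_{t<T\wedge\zeta_N}d_{\rm BL}(\mu_t^N,f_t)\to0 .$$

For exchangeable initial data this gives propagation of chaos, at every time in (a) and at every $t<T^*$ in (b). We obtain no rates. Regularizations that change the mobility or the diffusion can lead to other dynamics after blow-up [DS], [LSV], and are not covered.

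The proof has three main steps. A monotonicity formula shows that a heavy atom cannot split or dissolve, even if its mass is exactly $8\pi$ (Section 4). A scale-invariant bound then holds for the mass around it (Section 5). Finally, two solutions are compared by duality with a diffusion killed on the atoms of one of them (Section 6).

### Results used without proof

Besides standard parabolic theory and stochastic calculus, we use two results of [BM]. They are needed only when $f_0$ has light atoms.

**(E1)** If $f_0$ has no heavy atom, then locally in time there is only one weakly continuous nonnegative solution of Duhamel's formula for (1) with $\sup_t t^{1/4}\|f_t\|_{4/3}<\infty$. For $f_0=\alpha\delta_0$ with $0<\alpha<8\pi$, it is $t^{-1}G_\alpha(x/\sqrt t)$, where $G_\alpha$ is smooth with Gaussian decay.

**(E2)** Let $0<\alpha<8\pi$ and $k>2$. The semigroup of
$$\partial_\tau U=\Delta U+\tfrac12\operatorname{div}(\xi U)-\operatorname{div}(U\,K*G_\alpha+G_\alpha\,K*U)$$
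decays exponentially in operator norm on the functions of zero integral in $L^2(\langle\xi\rangle^{2k}d\xi)$. This rests on the spectral gap of Campos and Dolbeault [CD]. The weighted $L^{4/3}$ version in [EM] would serve equally well.

The facts from [FT2] needed for Theorem 3(b) are stated in Section 7.

**Notation.** We fix $\kappa=7/4$ and a smooth radial cutoff $0\le\chi\le1$, equal to $1$ on $B_1$ and supported in $B_2$. The total variation norm is $\|\cdot\|$. To *rescale* a solution is to push it forward by $x\mapsto(x-x_0)/r$ and divide time by $r^2$. This preserves solutions and masses.

## 2. The defect measure and compactness

The integrand in (3) is bounded by $C\|\nabla^2\varphi\|_\infty$. Testing with $\chi(x/R)$ shows that mass is conserved. By approximation, (3) holds for $\varphi\in C_b^2$, and for time-dependent test functions with the extra term $f_s(\partial_s\varphi)$.

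**Lemma 4.** For a.e. $t$, all atoms of a solution $f_t$ are heavy and $\nu_t=4\pi\sum_zf_t(\{z\})\,I\,\delta_z$. Consequently
$$\frac d{dt}f_t(\varphi)=\mathcal L(f_t,\varphi):=\rho_t(\Delta\varphi)+\frac12\iint H_\varphi\,df_t\,df_t \tag{6}$$
for all $\varphi\in C_c^2$, outside a null set of times independent of $\varphi$.

*Proof.* As in [FT1], we use a two-particle test function. For $F\in C_c^\infty(\mathbb R^4)$, the derivative of $\iint F\,df_s\,df_s$ is the integrand of (3) evaluated at
$$\varphi_s(x)=\int(F(x,y)+F(y,x))\,f_s(dy).$$
This holds for tensor products by the product rule, and in general by density.

Take $F=r^2\xi(y)h((x-y)/r)$, where $\xi,h\in C_c^\infty$, $h$ is even, and $\nabla^2h(0)=Q$ is any symmetric matrix. As $r\to0$, both $F$ and $\nabla\varphi_s$ tend to zero uniformly. The Hessian $\nabla^2\varphi_s(x)$ stays bounded and tends to $2\xi(x)f_s(\{x\})Q$. Dominated convergence gives
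$$\int_0^t\sum_z\xi(z)f_s(\{z\})\;Q:\Big(f_s(\{z\})I-\frac{\nu_s(\{z\})}{4\pi}\Big)ds=0 .$$
Since $t,\xi,Q$ are arbitrary, the formula for $\nu$ follows. For an atom of mass $m$, (2) then reads $8\pi m\le m^2$. The null set in (6) can be chosen independently of $\varphi$ by separability. ∎

The next lemma is Poupaud's compactness argument.

**Lemma 5.** Let $f^n$ be continuous curves on $[0,T]$, each of constant mass at most $M$. Suppose they satisfy (2)–(3) with two changes:

- $H_\varphi$ is replaced by $\omega_n(x-y)H_\varphi$, where $0\le\omega_n\le1$ and $\omega_n\to1$ locally uniformly away from $0$;
- (3) holds up to an error tending to $0$ uniformly in $t$, for each $\varphi$ in a countable $C^2$-dense subset of $C_c^\infty$.

Then a subsequence converges vaguely, uniformly in $t$, to a solution $f$. If $f_0^n$ converges narrowly, the convergence is uniform in the narrow topology.

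If moreover $\omega_n=1$, $\nu^n=0$ and $\int_0^T(f^n_s\otimes f^n_s)(\{x=y\})\,ds\to0$, then for a.e. $t$ every atom of $f_t$ has mass exactly $8\pi$.

*Proof.* The functions $f_t^n(\varphi)$ are uniformly Lipschitz up to vanishing errors. So a subsequence converges vaguely, uniformly in $t$, to a vaguely continuous curve $f$. Put $e=(x-y)/|x-y|$ and
$$\Pi^n=\big[\omega_n(x-y)\,e\otimes e\,1_{x\ne y}\,f^n_s(dx)f_s^n(dy)+\nu^n_s(dx)\delta_x(dy)\big]ds .$$
The last two terms of (3) are the integral against $\Pi^n$ of
$$-\frac1{4\pi}\int_0^1\nabla^2\varphi(y+u(x-y))\,du,$$
which belongs to $C_0(\mathbb R^4)$.

We have $\operatorname{tr}\Pi^n\le f_s^n\otimes f_s^n\,ds$. Any vague limit $\Pi$ is therefore nonnegative with $\operatorname{tr}\Pi\le f_s\otimes f_s\,ds$. Off the diagonal it equals $e\otimes e\,f_s\otimes f_s\,ds$. Its diagonal part defines $\nu$, and (2)–(3) follow. The limit conserves mass, which gives the assertions about the narrow topology.

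Under the additional hypotheses, $\operatorname{tr}\Pi=f_s\otimes f_s\,ds$. Then (2) is an equality, and Lemma 4 gives $8\pi m=m^2$. ∎

## 3. Decay below the critical mass

The following is a localized form of Wei's Gaussian monotonicity formula [W].

**Lemma 6.** Suppose $\bar m:=\sup_{t-R^2\le s\le t}f_s(B(x_0,R))\le m<8\pi$. Then
$$f_t(B(x_0,r))\le C(M,m)\,\bar m\,(r/R)^\kappa\qquad(0<r\le R).$$

*Proof.* Rescale and translate so that $x_0=0$, $R=1$, $t=0$. We may assume $r\le1/4$. Set
$$\tau=r^2-s,\qquad g=e^{-|x|^2/4\tau},\qquad\varphi=\chi(4x)g.$$
We have $(\partial_s+\Delta)g=-g/\tau$. The function $g-\varphi$, its time derivative, its Hessian and $(g-\varphi)/\tau$ are bounded uniformly in $\tau$.

For any function $A$,
$$\frac{(x-y)\cdot(xA(x)-yA(y))}{|x-y|^2}=\frac{A(x)+A(y)}2+\frac{(A(x)-A(y))(|x|^2-|y|^2)}{2|x-y|^2}. \tag{7}$$
Since $g$ is radially decreasing, $H_g\le(g(x)+g(y))/(8\pi\tau)$. Hence
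$$H_\varphi(x,y)\le\frac{\varphi(x)+\varphi(y)}{8\pi\tau}+C\qquad(x,y\in B_1).$$
For $x\in B_1$, $y\notin B_1$ and any $\eta>0$, we have $|H_\varphi|\le C|\nabla\varphi(x)|\le\eta\varphi(x)/(M\tau)+C_\eta$. Thus $E(s)=f_s(\varphi_s)$ satisfies
$$E'\le-\frac p\tau E+C\bar m,\qquad p=1-\frac m{8\pi}-\eta .$$
Choose $\eta$ so that $p\in(0,1)$. Integrating $(\tau^{-p}E)'\le C\bar m\tau^{-p}$ over $[-1,0]$ gives $f_0(B_r)\le C\bar m r^{2p}$.

This proves the lemma for $m\le1$, since we can then take $2p=\kappa$. In general, the estimate just proved gives $c=c(M,m)\in(0,1/2)$ such that $f_s(B_c)\le1$ for $s\in[-1/2,0]$. Apply the case $m=1$ with radius $c$. ∎

In particular, $f_t$ has no light atom for $t>0$.

## 4. Heavy atoms do not dissolve

Define $q=1$ on $[0,\frac12]$, $q(u)=\cos^2(\frac\pi2(u-\frac12))$ on $[\frac12,\frac32]$, and $q=0$ beyond. Put
$$\Phi(u)=\int_u^\infty q,\qquad\vartheta(x)=\Phi(|x|^2),\qquad A(x)=q(|x|^2).$$
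Then $\vartheta\in C_c^2(B_2)$, $\nabla\vartheta=-2xA$, and $\vartheta=1-|x|^2$ for $|x|^2\le\frac12$. Since $q$ is log-concave, $\Phi/q$ is nonincreasing. Hence $\Phi\le q/2$ on $[\frac12,\frac32]$, and
$$A-\vartheta\ge\tfrac13|x|^2A. \tag{8}$$
Also $q\ge\frac12$ on $[0,1]$, and $\Phi''\geq0$ is nonincreasing on $[1,\infty)$. Therefore
$$\sup_{v\ge u}\Phi''(v)\le C(q+\Phi'')(u). \tag{9}$$

**Lemma 7.** There are absolute constants $\eta_0,c_0\in(0,1)$ with the following property. Let $\mu$ have mass at most $M$ and no light atom. Suppose
$$\mu(\nabla\vartheta)=0,\qquad\Psi:=\mu(\vartheta)\ge1,\qquad\int_{|y|\ge1/2}\frac{\mu(dy)}{|y|}\le\eta_0.$$
Then $\mathcal L(\mu,\vartheta)\ge c_0\,\mu(|x|^2A)-M(8\pi-\Psi)_+$.

*Proof.* Let $k(x,y)$ be the expression (7), so that $H_\vartheta=k/\pi$ off the diagonal. Set
$$v(y)=\frac{(A(y)-1)\,y}{|y|^2},\qquad\Gamma(x)=|x|^2(q+\Phi'')(|x|^2),$$
$$E(x,y)=k(x,y)-A(x)A(y)-A(x)\,x\cdot v(y)-A(y)\,y\cdot v(x).$$
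We claim that, for $|x|\le|y|$ and $x\neq y$,
$$|E(x,y)|\le C\,\Gamma(x)\,\frac{1_{|y|\ge1/2}}{|y|}. \tag{10}$$

If $|y|^2\le\frac12$, then $E=0$.

If $|x|\le\frac12$ and $|y|^2>\frac12$, then $v(x)=0$, $\Gamma(x)=|x|^2$, and Taylor's formula gives
$$k=1+(1-A(y))\frac{y\cdot(x-y)}{|x-y|^2}=A(y)+x\cdot v(y)+O(|x|^2/|y|^2).$$

If $|x|>\frac12$, we may assume $|x|^2<\frac32$, since otherwise $E=0$. Each of the last three terms of $E$ is at most $CA(x)/|y|$ in size. The same holds for $k$ when $|y|>4$. When $|y|\le4$, (7) and (9) give $|k|\le C\Gamma(x)$. This proves (10).

Let $m_j\delta_{x_j}$ be the atoms of $\mu$ in $B_2$. They are heavy, so the last hypothesis forces $|x_j|<\frac12$. At these points $A=1$, $v=0$ and $\Phi''=0$. Put $P=\mu(A)$ and $P_c=P-\sum m_j\geq 0$.

Since $\mu(xA)=0$, the terms containing $v$ integrate to zero. Using $\Delta\vartheta=-4A+4|x|^2\Phi''$ and (10), we find
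$$2\pi\mathcal L(\mu,\vartheta)\ge P^2-\sum m_j^2-8\pi P_c+8\pi\mu(|x|^2\Phi'')-C\eta_0\,\mu(\Gamma).$$
Now
$$P^2-\sum m_j^2-8\pi P_c=P_c(P-\Psi)+\sum m_j(P-m_j)+P_c(\Psi-8\pi).$$
The first two terms on the right are nonnegative, and their sum is at least $\frac13\mu(|x|^2A)$. Indeed, if there is no atom in $B_2$, this follows from (8) and $P_c=P\ge1$. If there is an atom $x_1$, we use that $0$ is the barycentre of $A\mu$:
$$\mu(|x|^2A)\le\mu(|x-x_1|^2A)\le4(P-m_1).$$
Thus $2\pi\mathcal L(\mu,\vartheta)\ge(\frac13-C\eta_0)\mu(\Gamma)-M(8\pi-\Psi)_+$. Take $\eta_0$ small. ∎

**Proposition 8.** There is $\varepsilon_0(M)\in(0,1/8)$ with the following property. Let $\varepsilon\le\varepsilon_0$, $m_0\ge8\pi$ and $0<t_1-t_0\le\varepsilon^2R^2$. Suppose a solution satisfies
$$f_s(B_{4R})\le m_0+\varepsilon,\qquad f_s(B_{4R}\setminus B_R)\le\varepsilon\qquad(t_0\le s\le t_1). \tag{11}$$
Suppose also that, for some $z\in B_R$,
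$$\Psi_0:=\int\vartheta\Big(\frac{x-z}{\sqrt{c_0(t_1-t_0)}}\Big)f_{t_0}(dx)\ge m_0 .$$
Then $f_{t_1}$ has an atom in $B_R$ of mass at least $\Psi_0$.

*Proof.* Let $\lambda(s)^2=c_0(t_1-s)$ and
$$\Psi(s)=\max_{|X|\le2R}\int\vartheta\Big(\frac{x-X}{\lambda(s)}\Big)f_s(dx).$$
This function is locally Lipschitz on $[t_0,t_1)$. Consider a time $s$ at which $\Psi$ is differentiable, the conclusions of Lemma 4 hold, and $\Psi(s)>m_0-\varepsilon$. Let $X$ be a maximizer, and let $\mu$ be the image of $f_s$ under $x\mapsto(x-X)/\lambda$.

By (11), $B(X,2\lambda)$ meets $B_R$. Since $\lambda\le\varepsilon R$, the maximum is interior, so $\mu(\nabla\vartheta)=0$. Since $\vartheta\le\frac34$ outside $B_{1/2}$, we have $f_s(B_{4R}\setminus B(X,\lambda/2))\le8\varepsilon$. Hence
$$\int_{|y|\ge1/2}|y|^{-1}d\mu\le(16+M)\varepsilon\le\eta_0 .$$
The integral with this fixed $X$ touches $\Psi$ from below at $s$, so the two derivatives agree. Lemma 7 gives
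$$\Psi'(s)=\lambda^{-2}\big[\mathcal L(\mu,\vartheta)-c_0\mu(|x|^2A)\big]\ge-M\lambda^{-2}(8\pi-\Psi(s))_+ .$$

Initially $\Psi\ge\Psi_0\geq m_0\ge8\pi$. As long as $\Psi>m_0-\varepsilon$, Gronwall's lemma gives $(8\pi-\Psi)_+=0$, so $\Psi$ is nondecreasing. Therefore $\Psi\ge\Psi_0$ on all of $[t_0,t_1)$.

Let $X_1$ be a limit point of maximizers as $s\uparrow t_1$. By narrow continuity, every closed ball around $X_1$ has $f_{t_1}$-mass at least $\Psi_0$. By (11), $X_1\in B_R$. ∎

## 5. The structure of an arbitrary solution

**Proposition 9.** Every solution satisfies Theorem 1(c). Taking $t_0=0$, there are $T,C>0$ such that, for $0<s<t\le T$, $x\in\mathbb R^2$ and $r>0$,
$$\rho_t(B(x,r))\le C\Big(\frac r{\sqrt t}\Big)^\kappa,\qquad 0\le m_j(t)-m_j(s)\le C\Big(\frac{t-s}s\Big)^{\kappa/2}. \tag{12}$$

*Proof.* In Steps 1–3 we consider one heavy atom of $f_0$, say $m_0\delta_0$. Constants denoted by $C$ in these steps depend only on $M$.

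**Step 1: following the atom.** Let $\varepsilon\le\varepsilon_0$ be small, to be fixed in terms of $M$. Choose $R$, and then $T\le\varepsilon^2R^2$, so that (11) holds on $[0,T]$. By Proposition 8, $f_t$ has an atom at some $X(t)\in B_R$ of mass $m(t)\in[m_0,m_0+\varepsilon]$. The remaining mass in $B_{4R}$ is at most $\varepsilon$.

Applying Proposition 8 from later initial times shows that $m$ is nondecreasing. Any limit point of $X(s)$ as $s\to t$ is a heavy atom of $f_t$, so $X$ is continuous. Narrow continuity also gives $m(0+)=m_0$.

**Step 2: displacement.** Put $\hat f_\sigma=f_\sigma-m(\sigma)\delta_{X(\sigma)}$ and, for $r\le\sqrt T$,
$$\Theta(\sigma,r)=\int\min\Big(1,\frac r{|y-X(\sigma)|}\Big)\hat f_\sigma(dy)\le C\varepsilon .$$
We claim that, with $r=\sqrt{t-s}$,
$$|X(t)-X(s)|\le Cr\sup_{\sigma\in[s,t]}\Theta(\sigma,r),\qquad m(t)-m(s)\le C\sup_{\sigma\in[s,t]}\rho_\sigma(B(X(\sigma),3r)). \tag{13}$$

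Let $\varphi(x)=y_i\chi(y)$ with $y=(x-X(s))/r$ and $i\in\{1,2\}$. As long as $|X(\sigma)-X(s)|\le r/2$, we have
$$|H_\varphi(x,x')|\le Cr^{-2}\min(1,r/|x'-X(\sigma)|)\qquad\text{for all }x,x'.$$
Every off-diagonal pair contains a point other than $X(\sigma)$. Hence $|\mathcal L(f_\sigma,\varphi)|\le Cr^{-2}\Theta$. Moreover $f_\sigma(\varphi)=m(\sigma)(X(\sigma)-X(s))_i/r+O(\Theta)$.

Integration gives $|X(\sigma)-X(s)|\le Cr\sup\Theta\le C\varepsilon r<r/2$. By continuity this holds up to time $t$. For the second inequality in (13), use $\varphi=\chi(y)$, and note that $H_\varphi$ vanishes unless one of its arguments lies in $\operatorname{supp}\nabla\varphi$.

**Step 3: decay around the atom.** Define
$$S(t,r)=\sup_{r'\le r}\rho_t\big(\{r'/2<|x-X(t)|\le r'\}\big).$$
We show that, for suitable $\theta\in(0,\frac14)$ and $\varepsilon$,
$$S(t,\theta r)\le\theta^\kappa\sup_{t-r^2\le s\le t}S(s,r)\qquad(r^2\le t\le T). \tag{14}$$
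The right side is nondecreasing in $r$, so it suffices to bound the mass of the annulus of outer radius $\theta r$. Rescale and translate so that $r=1$, $t=0$ and $X(0)=0$. By Step 2, $|X(s)|\le C\varepsilon$ on $[-1,0]$.

Let $\gamma=m_0/2\pi\ge4$ and $\tau=\theta^2-s$. The function
$$\psi=|x|^\gamma\,\tau^{-1-\gamma/2}e^{-|x|^2/4\tau}$$
is $|x|^\gamma$ times the radial heat kernel in dimension $2+\gamma$. It solves
$$L_0\psi:=(\partial_s+\Delta+m_0K\cdot\nabla)\psi=0 .$$
Let $\varphi=\chi(4x)(1-\chi(x/\theta^3))\psi$, which is supported in $\Omega=\{\theta^3\le|x|\le\frac12\}$. The outer cutoff contributes at most $C$ to $|L_0\varphi|$. The inner cutoff contributes at most
$$C\theta^{3(\gamma-2)}\theta^{-2-\gamma}=C\theta^{2\gamma-8}\le C .$$

For $\varepsilon$ small in terms of $\theta$, we have $|m(s)K(x-X(s))-m_0K(x)|\le C_\theta\varepsilon$ on $\Omega$. Also
$$\iint|H_\varphi|\,d\hat f_s\,d\hat f_s\le C_\theta\,\Theta(s,1)\rho_s(\Omega)\le C_\theta\,\varepsilon\rho_s(\Omega).$$
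Therefore $\frac d{ds}f_s(\varphi_s)\le(C+C_\theta\varepsilon)\rho_s(\Omega)$.

At $s=-1$ we have $\varphi\le C1_\Omega$. At $s=0$ we have $\varphi\ge\theta^{-2}/C$ on $\{\theta/2<|x|\le\theta\}$. Finally, $\Omega$ is covered by $C\log(1/\theta)$ dyadic annuli centred at $X(s)$, of radius at most $1$. So the mass to be estimated is at most
$$(C+C_\theta\varepsilon)\,\theta^2\log(1/\theta)\sup_sS(s,1).$$
Choosing first $\theta$ and then $\varepsilon$ proves (14).

Iterate (14) with the radii $\theta^k\sqrt t/2$, whose squares sum to less than $t/2$. This gives $S(t,r)\le C(r/\sqrt t)^\kappa$. Since $\rho_t(\{X(t)\})=0$, summing over annuli yields
$$\rho_t(B(X(t),r))\le C(r/\sqrt t)^\kappa. \tag{15}$$

**Step 4: other centres.** Let $x\in B_{2R}$ and $\ell=\frac12\min(|x-X(t)|,\sqrt t)$. For $r\ge\ell$, the first bound of (12) follows from (15) or from the bound on the total mass.

Suppose $r<\ell$. For $s\in[t-\ell^2,t]$, Step 2 shows that $X(s)\notin B(x,\ell)$. Together with (15), this gives $f_s(B(x,\ell))\le\min(\varepsilon,C(\ell/\sqrt t)^\kappa)$. Lemma 6 now gives the bound.

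Do this at each heavy atom $x_j$ of $f_0$, with $R$ so small that the balls $B(x_j,4R)$ are disjoint. After reducing $T$, there is $m<8\pi$ such that
$$f_s(B(x,\sqrt T))\le m\qquad\text{for }s\le T,\ x\notin\textstyle\bigcup_jB(x_j,2R).$$
Otherwise tightness and narrow continuity would produce another heavy atom of $f_0$. Lemma 6 with radius $\sqrt t$ handles these remaining centres, and there are no other heavy atoms.

The second bound in (12) follows from (13). Since $\kappa>1$, we also get $\|K*\rho_t\|_\infty\le C/\sqrt t$ and $\Theta(\sigma,r)\le Cr/\sqrt\sigma$. By (13), each $X_j$ is locally Lipschitz on $(0,T]$.

**Step 5: the equations.** For $t>0$ we can now write $\frac12\iint H_\varphi\,df\,df=f(\nabla\varphi\cdot K*f)$, with absolutely convergent integrals. Test (6) with $\xi(s)\,r\,y_i\chi(y)$, where $y=(x-X_j(s))/r$ and $\xi\in C_c^\infty(0,T)$. By (12), the contribution of $\rho$ is $O(r^{\kappa-1})$. Letting $r\to0$ gives
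$$\int\xi\,m_j\big((K*f)(X_j)-\dot X_j\big)\,ds=0 .$$
This is the first equation in (4). Subtracting the chain rule for $\sum m_j\varphi(s,X_j)$ from (6) gives the second, in the form
$$d\,\rho_s(\varphi_s)=\rho_s\big(\partial_s\varphi+\Delta\varphi+\nabla\varphi\cdot K*f_s\big)\,ds-\sum_j\varphi(s,X_j(s))\,dm_j(s). \tag{16}$$
Away from the atoms the drift is locally bounded, so the usual interior bootstrap shows that $\rho_t$ is smooth in $x$ there. ∎

## 6. Uniqueness

Let $f$ and $\tilde f$ be solutions with the same initial value. It suffices to prove that they agree for a short time. Indeed, the set of times at which they agree is closed, and the initial measure is arbitrary.

If $f_0$ has no heavy atom, Proposition 9 gives $\|K*f_s\|_\infty\le Cs^{-1/2}$. Testing with the backward heat flow gives Duhamel's formula, and then
$$\|f_t\|_{4/3}\le Ct^{-1/4}+C\int_0^t(t-s)^{-3/4}s^{-1/2}ds\le Ct^{-1/4}.$$
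So (E1) applies. In particular, the only solution starting from $\alpha\delta_0$, $\alpha<8\pi$, is the self-similar one.

In general, apply Proposition 9 to both solutions, with $X_j(0)=\tilde X_j(0)=x_j$. Put $w=\rho-\tilde\rho$ and
$$D(t)=\sup_{0<s\le t}\Big[\|w_s\|+\sum_j|m_j-\tilde m_j|(s)+\sum_j\frac{|X_j-\tilde X_j|(s)}{\sqrt s}\Big].$$
This is finite by (13). Assume that $D(t)>0$ for all $t>0$. We will show that $D(t)=o(D(t))$ as $t\to0$, which is absurd.

### Step 1: smallness away from the light atoms

Define
$$V(t,x)=\int\Big[\frac{\sqrt t}{|x-y|}+\Big(\frac{\sqrt t}{|x-y|}\Big)^{3/2}\Big](\rho_t+\tilde\rho_t)(dy).$$
By (12), $V\le C$. We claim that, for any $t_n\to0$,
$$V(t_n,y_n)\to0\quad\text{if }\ \frac{|y_n-z|}{\sqrt{t_n}}\to\infty\ \text{ for every light atom $z$ of }f_0. \tag{17}$$

By (12), the regions $|x-y|\le\sqrt t/L$ and $|x-y|\ge L\sqrt t$ contribute $O(L^{-1/4})$ to $V$. So it suffices to show that $\rho_{t_n}(B(y_n,L\sqrt{t_n}))\to0$ for each $L$, and likewise for $\tilde\rho$.

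Since $\rho_t\to\rho_0$ narrowly, this is clear unless a subsequence of $y_n$ tends to a light atom $z$. In that case, testing (6) with a cutoff gives
$$\rho_t(B(z,L'\sqrt t))\ge\rho_0(\{z\})-C/L'^2$$
for each $L'$ and small $t$. This ball is eventually disjoint from $B(y_n,L\sqrt{t_n})$, and both balls shrink to $z$. The upper limit of the mass in question is thus at most $C/L'^2$. This proves (17).

In particular, $V(t,X_j(t))$ and $V(t,\tilde X_j(t))$ tend to $0$. By (4), the atoms of both solutions have speed $o(t^{-1/2})$.

### Step 2: the dual problem

Let $b(s,x)=\sum_jm_j(s)K(x-X_j(s))$, and define $\tilde b$ likewise. Fix a small $t$ and $g\in C_c(\mathbb R^2)$ with $|g|\le1$. Let $Y$ solve $dY=\sqrt2\,dB+b\,ds$, killed when it reaches one of the curves $X_j$. Put
$$\varphi(s,x)=\mathbb E_{s,x}\big[g(Y_t);\ Y\text{ is alive at time }t\big],$$
with $\varphi=0$ on the curves. Off the curves, $\varphi$ is a classical solution of $(\partial_s+\Delta+b\cdot\nabla)\varphi=0$ with terminal value $g$.

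Write $d(s,x)=\min_j|x-X_j(s)|$ and $\Lambda=(t/s)^{1/8}$. We claim that
$$|\varphi|\le\min\Big(1,\frac{\Lambda d^2}{t-s}\Big),\qquad|\nabla\varphi|\le C\Lambda\,\frac{\min(d,\sqrt{t-s})}{t-s}. \tag{18}$$

Let $y=x-X_j(s)$ and consider the region $0<|y|^2<t-s$. For small $t$, the vector $u=b-m_jK(y)-\dot X_j$ satisfies $|u|\le1/(4\sqrt s)$ there. Since $m_j\ge8\pi$,
$$(\partial_s+\Delta+b\cdot\nabla)|y|^2=4-\frac{m_j}\pi+2y\cdot u\le-3+\frac{|y|^2}{8s}.$$
It follows that $\Lambda|y|^2/(t-s)$ is a nonnegative supersolution in this region. A path that survives until time $t$ must leave the region through $|y|^2=t-s$, where the supersolution is at least $1$. Optional stopping gives the first bound in (18).

Now let $r=\frac14\min(d,\sqrt{t-s})$. On the cylinder $[s,s+r^2]\times B(x,r)$, the distance to the atoms is comparable to $d$, and $|\nabla^kb|\le C_kr^{-1-k}$. Interior estimates give
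$$r|\nabla\varphi|+r^2(|\nabla^2\varphi|+|\partial_s\varphi|)\le C\min(1,\Lambda d^2/(t-s)). \tag{19}$$
This proves (18). It also shows that $\partial_s\varphi$ and $\nabla^2\varphi$ are bounded on compact subintervals of $(0,t)$.

### Step 3: the diffuse parts

We may use $\varphi$ in (16) for both solutions. To justify this, mollify $\varphi$. The derivatives converge boundedly off the curves, and the curves are negligible for both $\rho_s\,ds$ and $\tilde\rho_s\,ds$.

As $s\uparrow t$, $w_s(\varphi_s)\to w_t(g)$, since $\rho_t$ and $\tilde\rho_t$ have no atoms. As $s\downarrow0$, $w_s(\varphi_s)\to0$. Indeed, by (19) the bounded functions $\varphi_s$ are equicontinuous away from the $x_j$, and both measures tend to $\rho_0$, which does not charge the $x_j$. Hence
$$w_t(g)=\int_0^t\Big[w_s(\nabla\varphi\cdot K*\rho_s)+\tilde\rho_s(\nabla\varphi\cdot K*w_s)+\tilde\rho_s\big(\nabla\varphi\cdot(b-\tilde b)\big)\Big]ds+\sum_j\int_0^t\varphi(s,\tilde X_j)\,d\tilde m_j .$$

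Put $I(t)=\sup_{s\le t}\int V(s,x)\,|w_s|(dx)$. By Fubini's theorem and (18), the first two terms contribute at most
$$CI(t)\int_0^t\Lambda\,(t-s)^{-1/2}s^{-1/2}ds\le CI(t).$$

For the third term we use the identity
$$|K(x-X)-K(x-\tilde X)|=\frac{|X-\tilde X|}{2\pi|x-X||x-\tilde X|}. \tag{20}$$
By (18), $|\nabla\varphi|\le C\Lambda|x-X_j|^{1/2}(t-s)^{-3/4}$. Also
$$|x-X_j|^{-1/2}|x-\tilde X_j|^{-1}\le|x-X_j|^{-3/2}+|x-\tilde X_j|^{-3/2}.$$
Separating the differences of masses from the differences of positions, we bound the third term by
$$CD(t)\sum_j\int_0^t\Lambda\Big[\frac1{(t-s)^{1/2}s^{1/2}}+\frac1{(t-s)^{3/4}s^{1/4}}\Big]\big(V(s,X_j)+V(s,\tilde X_j)\big)ds=o(D(t)).$$

For the last term, $\varphi(s,X_j)=0$ and (18) give $|\varphi(s,\tilde X_j)|\le CD(t)(t/(t-s))^{1/2}$. Split the integral at $(1-\eta)t$, with $\eta<\frac12$, and use (12) on dyadic intervals near $t$:
$$\int_0^t\Big(\frac t{t-s}\Big)^{1/2}d\tilde m_j(s)\le\eta^{-1/2}\big(\tilde m_j(t)-\tilde m_j(0)\big)+C\eta^{(\kappa-1)/2}.$$
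Letting $t\to0$ and then $\eta\to0$ shows that the left side is $o(1)$. Taking the supremum over $g$, we obtain
$$\|w_t\|\le CI(t)+o(D(t)). \tag{21}$$

### Step 4: the atoms

Fix $j$ and put $y=(x-x_j)/\sqrt t$. Let $\varphi$ now be $\chi(y)$ or $y_i\chi(y)$. For small $t$ and $s\le t$, Step 1 shows that $X_j(s)$ and $\tilde X_j(s)$ lie in $B(x_j,\sqrt t)$, where $\varphi$ is affine. The other atoms lie outside the support. Thus $\nabla\varphi(X_k)=\nabla\varphi(\tilde X_k)$ for every $k$.

Expand $\mathcal L(f_s,\varphi)-\mathcal L(\tilde f_s,\varphi)$. The terms containing $w_s$ are at most $C\|w_s\|/t$. The interactions between distinct atoms differ by at most $CD(t)/\sqrt t$. What remains is
$$\sum_k\int\big[m_kH_\varphi(x,X_k)-\tilde m_kH_\varphi(x,\tilde X_k)\big]\tilde\rho_s(dx).$$
By the bounds on the derivatives of $\varphi$ and (20),
$$|H_\varphi(x,\tilde X_k)|\le\frac C{\sqrt t\,|x-\tilde X_k|},\qquad|H_\varphi(x,X_k)-H_\varphi(x,\tilde X_k)|\le\frac{C|X_k-\tilde X_k|}{t\,|x-\tilde X_k|}.$$
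So the remainder is at most $CD(t)(st)^{-1/2}\sum_kV(s,\tilde X_k)$. Integrating in $s$,
$$|(f_t-\tilde f_t)(\varphi)|\le C\sup_{s\le t}\|w_s\|+o(D(t)).$$

The choice $\varphi=\chi(y)$ gives a bound of the same form for $|m_j-\tilde m_j|(t)$. The choice $\varphi=y_i\chi(y)$ then gives it for $|X_j-\tilde X_j|(t)/\sqrt t$. With (21), we conclude that
$$D(t)\le CI(t)+o(D(t)). \tag{22}$$
If $f_0$ has no light atom, (17) gives $I(t)=o(D(t))$, and the proof is complete.

### Step 5: light atoms

By (17) and a diagonal argument, for each $\eta>0$ there are finitely many light atoms $z$ and a number $L$ such that, for small $t$, $V(t,\cdot)\le\eta$ outside the balls $B(z,L\sqrt t)$. In view of (22), it remains to prove that for each light atom $z$ and each $L$,
$$|w_t|(B(z,L\sqrt t))=o(D(t)). \tag{23}$$

Suppose that the ratio of the left side to $D(t)$ stays above some $c>0$ along a sequence $t_n\to0$. Rescale both solutions around $z$ by $\sqrt{t_n}$, obtaining $f^n,\tilde f^n$ on $[0,1]$. Their initial values tend vaguely to $\alpha\delta_0$, where $\alpha=f_0(\{z\})<8\pi$. By Lemma 5 and the start of this section, both converge vaguely to $G_s=s^{-1}G_\alpha(\cdot/\sqrt s)$.

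The measures $W^n=(\rho^n-\tilde\rho^n)/D(t_n)$ satisfy $\|W^n_s\|\le1$ and $W_0^n=0$. On any fixed ball, for large $n$,
$$\partial_sW^n=\Delta W^n-\operatorname{div}F^n,\qquad F^n=(K*f^n)W^n+(K*W^n)\tilde\rho^n+O(\sqrt{t_n})\,\tilde\rho^n .$$
The last term comes from $b-\tilde b$. By (12), $F_s^n$ has total variation at most $Cs^{-1/2}$ on the ball.

Along a subsequence, therefore, $W_s^n\to W_s$ vaguely for all $s$. Duhamel's formula with a spatial cutoff bounds $W_1^n$ in the fractional Sobolev space $W^{1/2,1}_{\rm loc}$. So $W_1^n$ converges in $L^1_{\rm loc}$, and $W_1\ne0$.

For $s>0$, (12) implies that $K*f_s^n\to K*G_s$ locally uniformly. It also implies that $K*(\xi\tilde\rho^n_s)\to K*(\xi G_s)$ in $C_0(\mathbb R^2)$ for $\xi\in C_c$. We can thus pass to the limit in the equation, and obtain
$$W_s=-\int_0^s\operatorname{div}e^{(s-\sigma)\Delta}F_\sigma\,d\sigma,\qquad F=(K*G)W+(K*W)G. \tag{24}$$
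In particular, $\int W_s=0$ and $\|W_s\|_{4/3}\le Cs^{-1/4}$. The Hardy–Littlewood–Sobolev inequality gives $\|F_s\|_{4/3}\le Cs^{-3/4}$. Duhamel's formula from time $s/2$ then gives $\|W_s\|_3\le Cs^{-2/3}$.

Next, $|K*G_s|\le Cs^{-1/2}\langle x/\sqrt s\rangle^{-1}$, and $G_\alpha$ has Gaussian decay. Hence
$$\|\langle x/\sqrt s\rangle^{k+1}F_s\|_1\le C_ks^{-1/2}\|\langle x/\sqrt s\rangle^kW_s\|_1 .$$
By (24) and induction, $\sup_{s\le1}\|\langle x/\sqrt s\rangle^kW_s\|_1<\infty$ for every $k$.

By interpolation, $U(\tau,\xi)=e^\tau W_{e^\tau}(e^{\tau/2}\xi)$ is bounded in $L^2(\langle\xi\rangle^{2k}d\xi)$ for $\tau\le0$. It has zero integral and solves the linear equation in (E2), whose mild $L^1$ solutions are unique by Gronwall's lemma. Applying (E2) from an initial time tending to $-\infty$ gives $U(0)=0$. This contradicts $W_1\ne0$, proves (23), and completes the proof of uniqueness. ∎

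## 7. Proofs of the theorems

### Theorem 1

Apply Lemma 5 to the global classical solutions with smooth kernel and smooth data used in [FT1]. This gives existence. Section 6 gives uniqueness. Lemma 5 and uniqueness give (b), and Proposition 9 gives (c). ∎

### Theorem 2

(b) Let $f^{(t)}$ be $f$ rescaled by $\sqrt t$. As $t\to\infty$, $f_0^{(t)}\to M\delta_0$. This measure is a stationary solution, with $\nu=4\pi MI\delta_0$. By Theorem 1(b), $f^{(t)}\to M\delta_0$ uniformly on $[0,2]$. For small $\varepsilon$, apply Proposition 8 on $[1,2]$ with $m_0=M-\varepsilon$ and $R=1/\varepsilon$. It shows that, for all large $t$, $f_{2t}$ has an atom of mass at least $M-\varepsilon$.

(a) Proposition 9 gives $T^*>0$. Suppose $T^*<\infty$. By narrow continuity, $f_{T^*}$ has a heavy atom. We claim that
$$f_t\text{ has an atom of mass strictly larger than }8\pi\text{ for all }t>T^*\text{ close to }T^*. \tag{25}$$

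On $(0,T^*)$ the drift $K*f$ is locally bounded by Lemma 6, so $f>0$ by the strong maximum principle. Let $x_0$ not be an atom of $f_{T^*}$. For small $r$, Lemma 6 bounds $K*f$ by some $C_1$ on $[T^*-r^2,T^*]\times B(x_0,r)$. The function $\varphi=(r^2-|x-x_0|^2)_+^3$ satisfies $\Delta\varphi-C_1|\nabla\varphi|\ge-C_2\varphi$ for some $C_2$. Thus $e^{C_2s}f_s(\varphi)$ is nondecreasing on this time interval, and $f_{T^*}(\varphi)>0$.

So $\rho_{T^*}$ charges every open set. Apply Proposition 8 with $t_0=T^*$ at a heavy atom of mass $m_0$. Then $\Psi_0>m_0$, which proves (25).

By (25), $T^*<\infty$ implies $M>8\pi$. The converse follows from (b). By Lemma 4, the defect vanishes before $T^*$ and is nonzero immediately afterwards. The last assertion now follows from Theorem 1(a). ∎

### Theorem 3

(a) By Itô's formula, for $\varphi\in C_c^\infty$,
$$\mu_t^N(\varphi)=\mu_0^N(\varphi)+\int_0^t\Big[\mu_s^N(\Delta\varphi)+\frac12\iint\omega_N(x-y)H_\varphi\,d\mu_s^N\,d\mu_s^N\Big]ds+\mathcal N_t^{N,\varphi}. \tag{26}$$
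Here $\mathcal N^{N,\varphi}$ is a martingale with bracket at most $2M^2\|\nabla\varphi\|_\infty^2t/N$.

Realize all the systems on one probability space. By Doob's inequality, every subsequence has a further subsequence along which, almost surely, $\mu_0^N\to f_0$ and the martingales tend to zero locally uniformly for a countable dense set of $\varphi$. Lemma 5 and Theorem 1 give almost sure convergence to $f$ along this subsequence. This proves convergence in probability. The assertion about the regularized equation follows directly from Lemma 5 and Theorem 1.

(b) The parameter of [FT2] is $M/4\pi$, and its time variable differs from ours by a factor $2$. In our normalization, $Z$ is the diffusion with Dirichlet form
$$\int|\nabla F|^2\,\varpi\,dx,\qquad\varpi=\prod_{i<j}|x^i-x^j|^{-M/(2\pi N)},$$
and core $C_c^\infty(\mathcal X)$. Here $\mathcal X$ is the open set of configurations whose empirical measure has no heavy atom. For $N>3M/4\pi$ and distinct initial positions, [FT2] proves the following.

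- The weight $\varpi$ is locally integrable on $\mathcal X$, and the law of $Z_t$ on $\mathcal X$ is absolutely continuous for $t>0$.
- If $M<8\pi$, then $\zeta_N=\infty$.
- If $M\ge8\pi$, then $\zeta_N<\infty$, the limit $Z_{\zeta_N-}$ exists, and exactly $\lceil8\pi N/M\rceil$ particles meet at some point. In particular, $\mu^N_{\zeta_N-}$ has a heavy atom.

We first check (26) with $\omega_N=1$ on $[0,\zeta_N)$. Let $F(x)=\frac MN\sum\varphi(x^i)$, and let $LF$ be the integrand of (26), which is a bounded function of the configuration. For $h\in C_c^\infty(\mathcal X)$,
$$\int\nabla F\cdot\nabla h\,\varpi=-\int(LF)\,h\,\varpi .$$
To see this, replace $|x^i-x^j|^2$ by $|x^i-x^j|^2+\varepsilon$ in $\varpi$, integrate by parts, and use dominated convergence. Fukushima's decomposition [FOT, §5.5] then gives (26), with the same bracket bound, for quasi-every starting point. Absolute continuity and the Markov property at a time tending to $0$ extend it to all distinct initial positions. Absolute continuity also shows that $(\mu_s^N\otimes\mu^N_s)(\{x=y\})=M^2/N$ for a.e. $s<\zeta_N$.

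Extend $\mu^N$ by the constant value $\mu^N_{\zeta_N-}$ after explosion. Pass to an almost surely convergent subsequence as in (a), and fix an outcome. Consider any further subsequence along which $\zeta_N\to\zeta\in[0,\infty]$. By (26), Lemma 5 and uniqueness, $\mu^N_t\to f_{t\wedge\zeta}$ narrowly, locally uniformly in $t$.

If $\zeta<\infty$, the heavy atoms of $\mu^N_{\zeta_N-}$ produce a heavy atom of $f_\zeta$. Thus $\zeta\ge T^*$ in all cases. By the last part of Lemma 5, every atom of $f_t$ has mass exactly $8\pi$ for a.e. $t<\zeta$. By (25), this forces $\zeta\le T^*$. Hence $\zeta=T^*$, and both assertions follow. ∎
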